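\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tG}{\widetilde{G}}

\title{Orbit closure intersection for twisted quiver representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{orbit closure intersection problem} asks whether two points can be separated by an invariant polynomial. We solve it in randomized polynomial time for the action of $\SL_\alpha$ on the representations of an arbitrary quiver with an arbitrary dimension vector. For this action the gap can be exponentially small and the invariants can require exponential degree.

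The algorithm applies more generally to every group that contains $\SL_\alpha$ and acts by base changes and by rescaling the arrows. This class contains simultaneous conjugation, the left-right action and all torus actions, which so far were treated by separate methods. It also contains the action of $\SL\times\SL\times(\text{torus})$ on tensors of order three. The algorithm computes the closed orbit in an orbit closure and compares two closed orbits. It uses polynomially many field operations, and randomness is needed only to test whether a number is zero.
\end{abstract}

\tableofcontents

\section{Introduction}

Let a complex reductive group $G$ act linearly on a finite dimensional vector space. Every orbit closure contains exactly one closed orbit, and two orbit closures meet if and only if all invariant polynomials agree on them \cite{MFK}. Computing in the quotient therefore comes down to the following tasks.

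\begin{problem}\label{problem}
We are given points $X,Y$ with coordinates in $\Q(i)$.
\begin{enumerate}
\item \textbf{Nullcone membership:} Is $0\in\overline{G\cdot X}$?
\item \textbf{Orbit closure intersection:} Do $\overline{G\cdot X}$ and $\overline{G\cdot Y}$ meet?
\item \textbf{Closed orbit:} Find a point of the closed orbit in $\overline{G\cdot X}$.
\end{enumerate}
\end{problem}

The first task is the case $Y=0$ of the second. Polynomial time algorithms for the second are known for a short list of actions. The main entries are simultaneous conjugation and the closely related $\GL_\alpha$ action on quiver representations \cite{FS,DM20}, the left-right action \cite{AGLOW,DM20,IQ}, and torus actions \cite{BDMWW}. For tuples of tensors of higher order the problem is at least as hard as graph isomorphism \cite{LW}.

The action of $\SL_\alpha$ on quiver representations lies between these two groups of results. Maar \cite{Maar} singles it out as the difficult case among quiver actions. In this paper we solve all three tasks for it, and for a larger class of actions that also contains the torus actions.

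\subsection{Degree bounds and the gap}

The algorithms above for noncommutative groups rest on one of two properties. The first is that invariants of polynomial degree separate orbit closures. The second is that the \emph{gap}, the least norm of the moment map on the nonzero points of the nullcone, is inverse polynomial. In that case geodesic optimization decides nullcone membership in polynomial time \cite{BFGOWW}.

Both properties fail for $\SL_\alpha$. Derksen and Makam \cite{DM18} found quivers whose semi-invariants need exponential degree, and Franks and Reichenbach \cite{FR} found quivers with exponentially small gap. Maar \cite{Maar} proved that the gap is inverse polynomial in types $A$ and $\hat A$ and for trees with a uniform dimension vector, which settles nullcone membership for these families. He also showed that it is exponentially small already for star quivers with suitable dimension vectors.

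Two related problems are better understood. Equality of $\SL_\alpha$ orbits can be tested using module isomorphism, see \cite{DKMV} for the left-right action and the discussion in \cite{Maar}. Semistability with respect to a given weight $\sigma$ can be tested in time polynomial in the absolute values of the entries of $\sigma$ \cite{Hus,Che,IOS}. The weights that matter for $\SL_\alpha$, however, can be exponentially large.

\subsection{Twisted representations of quivers}

Let $Q=(Q_0,Q_1,h,t)$ be a quiver with $n$ vertices and $m$ arrows. Loops and oriented cycles are allowed. Let $\alpha$ be a dimension vector with positive entries, and put
\[ V_v:=\C^{\alpha(v)},\qquad V:=\bigoplus_{v\in Q_0}V_v,\qquad d:=\dim V. \]
A point $X\in\Rep_\alpha(Q)$ is a family of linear maps $X_a:V_{ta}\to V_{ha}$, which we also regard as endomorphisms of $V$. Let $\GL_\alpha:=\prod_v\GL(V_v)$, $\SL_\alpha:=\prod_v\SL(V_v)$ and $T:=(\C^\times)^{Q_1}$. The group $\tG:=\GL_\alpha\times T$ acts by
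\[ ((g,s)\cdot X)_a:=s_a\,g_{ha}X_a\,g_{ta}^{-1}. \]
We call $s\cdot X$ a \emph{twist} of $X$. The characters of $\tG$ are indexed by $\Gamma:=\Z^{Q_0}\times\Z^{Q_1}$:
\[ \chi_{(\sigma,p)}(g,s):=\prod_{v}\det(g_v)^{-\sigma(v)}\cdot s^p,\qquad s^p:=\prod_a s_a^{p(a)}. \]
For a subgroup $\Lambda\subseteq\Gamma$ let $G_\Lambda$ be the intersection of the kernels of the $\chi_\gamma$ with $\gamma\in\Lambda$. The groups $G_\Lambda$ are exactly the closed subgroups of $\tG$ that contain $\SL_\alpha$.

\begin{example}\label{examples}
\leavevmode
\begin{enumerate}
\item For $\Lambda=\Gamma$ we get $\SL_\alpha$, and for $\Lambda=0\times\Z^{Q_1}$ we get $\GL_\alpha$.
\item Choose a character $\psi_a$ of $\GL_\alpha$ for each arrow and impose $s_a=\psi_a(g)$. This gives the action of $\GL_\alpha$ on $\bigoplus_a\mathrm{Hom}(V_{ta},V_{ha})\otimes\psi_a$. If all $\alpha(v)=1$ and all arrows are loops, it is an arbitrary torus action.
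\item For the Kronecker quiver with $m$ arrows, impose $\det g_1=\det g_2=\prod_a s_a=1$. This gives the action of $\SL_k\times\SL_l\times\mathrm{ST}_m$ on $\C^k\otimes\C^l\otimes\C^m$, where $\mathrm{ST}_m$ is the diagonal torus of $\SL_m$.
\end{enumerate}
\end{example}

An \emph{operation} is a bit operation, an arithmetic operation in $\Q(i)$ or a zero test in $\Q(i)$. We say that something can be computed \emph{efficiently} if a deterministic algorithm computes it with a number of operations polynomial in $n,m,d$ and the bit length of the integer data, such as weights and generators of $\Lambda$. The entries of $X$ and $Y$ do not enter this bound.

\subsection{Our contribution, outline of the paper and open questions}

\begin{theorem}\label{main}
Given $Q$, $\alpha$, generators of $\Lambda$ in binary, and $X,Y\in\Rep_\alpha(Q)$ with entries in $\Q(i)$, all three tasks of Problem~\ref{problem} can be solved efficiently for $G=G_\Lambda$.
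\end{theorem}

The intermediate numbers may be too long to write down, but they are given by small arithmetic circuits, and this suffices for zero tests.

\begin{corollary}\label{BPP}
Orbit closure intersection and nullcone membership for the groups $G_\Lambda$ are in $\mathsf{BPP}$, where $Q$, $\alpha$ (in unary) and $\Lambda$ (in binary) are part of the input. In particular this holds for the action of $\SL_\alpha$ on the representations of any quiver.
\end{corollary}

No bound on the gap or on the degree of invariants is used. We work with the cone $C(X)\subseteq\Gamma\otimes\R$ spanned by the weights of the semi-invariants that do not vanish at $X$.

In Section~\ref{sec:king} we provide the basic subroutine, which finds the subrepresentations of maximal weight when $\sigma$ is given in binary. It repeatedly enlarges the algebra acting on $V$, so that the maximizers survive while the weights of the composition factors are halved.

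In Section~\ref{sec:degen} we optimize over the slices of $C(X)$ with fixed $\sigma$ and compute a degeneration of $X$ that belongs to the optimal face. The outer loop is cost scaling, as used by Hirai and Ikeda \cite{HI} for degrees of noncommutative determinants. The optimality criterion is a version of Langton's semistable reduction \cite{Lan}.

In Section~\ref{sec:closed} we combine this with the ellipsoid method to find the closed orbit in $\overline{G_\Lambda\cdot X}$. For tori this step specializes to the linear programming step of \cite{BDMWW}.

In Section~\ref{sec:equality} we compare two closed orbits. Module isomorphism does not suffice here, because the twist $s$ is unknown and can range over an exponentially large finite group. We degenerate to a representation that is isomorphic to all its twists, and put $X$ and $Y$ into a normal form near it. This is an explicit form of Luna's slice \cite{Luna} at a torus fixed point of the moduli space. Such fixed points were described by Weist \cite{Wei}. The normal form turns the problem into a system of monomial equations.

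Several questions remain. We do not treat bilinear forms, for which Pfaffians appear next to determinants. We do not decide equality of arbitrary non-closed orbits when $T$ acts. Our algorithm does not produce separating invariants, and it would be interesting to know whether these can be given by small circuits. Finally, our methods do not apply once the torus in Example~\ref{examples}(3) is replaced by $\SL_m$.

\section{Preliminaries}

We first relate semi-invariants to degenerations and recall King's theory. Then we list the algorithms that we use and reduce to bipartite quivers.

Subrepresentations, submodules and composition factors are always taken over $\C$. The objects that we compute are defined over $\Q(i)$. We write $\g:=\bigoplus_v\End(V_v)$, and $e_v\in\g$ is the projection onto $V_v$.

\subsection{Semi-invariants and degenerations}

The ring $R:=\C[\Rep_\alpha(Q)]^{\SL_\alpha}$ is the direct sum of the weight spaces
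\[ R_\gamma:=\{f \mid f(h\cdot X)=\chi_\gamma(h)f(X)\text{ for all }h\in\tG\text{ and all }X\},\qquad\gamma\in\Gamma. \]
The invariant ring of $G_\Lambda$ is $\bigoplus_{\gamma\in\Lambda}R_\gamma$. Let $C(X)$ be the real cone spanned by those $\gamma$ for which some $f\in R_\gamma$ has $f(X)\neq0$. It is a rational polyhedral cone, since $R$ is finitely generated. Its slices are denoted by
\[ P_\sigma(X):=\{p\in\R^{Q_1}\mid(\sigma,p)\in C(X)\}. \]

A one parameter subgroup of $\tG$ has the form $z\mapsto(z^\nu,z^c)$, where $c\in\Z^{Q_1}$ and $\nu\in\g$ is diagonalizable with integer eigenvalues. We write it as $\lambda=(\nu,c)$ and put
\[ \sigma(\nu):=\sum_v\sigma(v)\tr(\nu_v),\qquad\langle(\sigma,p),\lambda\rangle:=c\cdot p-\sigma(\nu). \]
Choose bases of the $V_v$ consisting of eigenvectors $b_i$ of $\nu$, with eigenvalues $\nu_i$. Then $\lambda(z)$ multiplies the entry $(X_a)_{ij}$ by $z^{c(a)+\nu_i-\nu_j}$. We call $\lambda$ \emph{admissible} for $X$ if $\lim_{z\to0}\lambda(z)\cdot X$ exists, that is, if
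\begin{equation}\label{admissible}
c(a)+\nu_i-\nu_j\ge0\quad\text{whenever }(X_a)_{ij}\neq0.
\end{equation}
In terms of the filtration $F^k:=\mathrm{span}\{b_i\mid\nu_i\ge k\}$ this reads $X_aF^k\subseteq F^{k-c(a)}$ for all $a$ and $k$. So both admissibility and the number $\sigma(\nu)$ depend on $\nu$ only through its filtration.

\begin{lemma}\label{limit}
Let $\lambda$ be admissible for $X$ with limit $X^0$, and let $f\in R_\gamma$. If $f(X)\neq0$, then $\langle\gamma,\lambda\rangle\ge0$. We have $f(X^0)=f(X)$ if $\langle\gamma,\lambda\rangle=0$, and $f(X^0)=0$ otherwise. In particular $C(X^0)=C(X)\cap\lambda^\perp$.
\end{lemma}
\begin{proof}
Let $z\to0$ in $f(\lambda(z)\cdot X)=z^{\langle\gamma,\lambda\rangle}f(X)$.
\end{proof}

The Hilbert--Mumford criterion, in the form \cite[Proposition 2.5]{King}, gives the converse:
\begin{equation}\label{HM}
C(X)=\{\gamma\mid\langle\gamma,\lambda\rangle\ge0\text{ for all $\lambda$ admissible for }X\}.
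\end{equation}

\subsection{$\sigma$-semistability}

For $\sigma\in\Z^{Q_0}$ and a representation $W$ put $\sigma(W):=\sum_v\sigma(v)\dim W_v$. We call $X$ \emph{$\sigma$-semistable} if $\sigma(V)=0$ and $\sigma(W)\le0$ for all subrepresentations $W$. The subrepresentations with $\sigma(W)=0$ are then called \emph{tight}. A nonzero $\sigma$-semistable representation is \emph{$\sigma$-stable} if only $0$ and $V$ are tight. A direct sum of $\sigma$-stable representations is \emph{$\sigma$-polystable}. Twisting does not change the set of subrepresentations, so it preserves these properties. We use the following facts from \cite[\S\S 2--4]{King}.

\begin{enumerate}
\item[(K1)] $X$ is $\sigma$-semistable if and only if $P_\sigma(X)\neq\emptyset$.
\item[(K2)] The $\sigma$-semistable representations form an abelian category whose simple objects are the $\sigma$-stable ones. So a $\sigma$-polystable $X$ has the form $\bigoplus_S S\otimes\C^{m_S}$ with pairwise non-isomorphic $\sigma$-stable $S$. We have $\End(X)=\prod_S\C^{m_S\times m_S}$, and every tight subrepresentation is a direct summand.
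\item[(K3)] If $X$ is $\sigma$-polystable, its orbit under $\GL_\alpha\cap\ker\chi_{(\sigma,0)}$ is closed. Since $\SL_\alpha$ is normal in this group, $\SL_\alpha\cdot X$ is closed as well.
\item[(K4)] Let $X,Y$ be $\sigma$-polystable and $\kappa\in\C^\times$. If $f(Y)=\kappa^kf(X)$ for all $k\ge0$, all $p$ and all $f\in R_{(k\sigma,p)}$, then $X\cong Y$. Indeed, $X$ and $Y$ then define the same point of King's moduli space.
\end{enumerate}

\subsection{Algorithmic tools}

Besides linear algebra over $\Q(i)$ and the computation of integer kernels \cite{KB}, we use three results.

\begin{enumerate}
\item[(A1)] Given a basis of a space $\mathcal B$ of matrices over $\Q(i)$, a subspace $Z$ maximizing $\dim Z-\dim\mathcal BZ$ can be found with polynomially many operations \cite[Theorem 1.5]{IQS}. The algorithm certifies optimality by the rank of a matrix in a blow-up of $\mathcal B$, so $Z$ is optimal among complex subspaces too.
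\item[(A2)] With polynomially many operations one can decide whether two representations are isomorphic, and find an isomorphism if they are \cite{BL}.
\item[(A3)] Consider rational polyhedra defined by inequalities of polynomial bit length, or polytopes with vertices of polynomial bit length. For these, exact separation and exact linear optimization are equivalent in oracle polynomial time. Either oracle also yields a rational point of the relative interior \cite[\S\S 6.4--6.5]{GLS}.
\end{enumerate}

\subsection{Reduction to bipartite quivers}

We call $Q$ \emph{bipartite} if every vertex is a source or a sink.

\begin{lemma}\label{bipartite}
It suffices to prove Theorem~\ref{main} for bipartite quivers.
\end{lemma}
\begin{proof}
Let $Q'$ have vertices $v^-,v^+$ of dimension $\alpha(v)$ for each $v\in Q_0$. Its arrows are $a:(ta)^-\to(ha)^+$ for $a\in Q_1$ and $\iota_v:v^-\to v^+$ for $v\in Q_0$. Let $G'$ be the group of those $(g^-,g^+,s)$ for which $s_{\iota_v}=1$ and $\det g^-_v=\det g^+_v$ for all $v$, and $(g^-,s|_{Q_1})\in G_\Lambda$. It is again of the form $G_{\Lambda'}$.

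Extend $X$ to a representation $j(X)$ of $Q'$ by putting the identity on each $\iota_v$. The map $j$ is equivariant for the diagonal embedding $G_\Lambda\to G'$. It takes values in the closed $G'$-stable set $\mathcal Y$ where all maps on the $\iota_v$ have determinant one. Define $r:\mathcal Y\to\Rep_\alpha(Q)$ by $r(X')_a:=(X'_{\iota_{ha}})^{-1}X'_a$. This map is equivariant for the projection $(g^-,g^+,s)\mapsto(g^-,s|_{Q_1})$, we have $r\circ j=\mathrm{id}$, and $j(r(X'))\in G'\cdot X'$. Hence $j$ and $r$ induce inverse bijections between the orbits in $\Rep_\alpha(Q)$ and in $\mathcal Y$, and these bijections preserve closure relations.
\end{proof}

Suppose that $Q$ is bipartite and $0\neq f\in R_{(\sigma,p)}$. Then $p\ge0$, and acting by scalars at a source $v$ shows that $\sum_{ta=v}p(a)=\sigma(v)\alpha(v)$. Therefore
\begin{equation}\label{bounded}
P_\sigma(X)\subseteq[0,\,d\|\sigma\|_\infty]^{Q_1}.
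\end{equation}

\section{King's criterion for weights in binary}\label{sec:king}

In this section $Q$ is arbitrary. A \emph{maximizer} is a subrepresentation, or submodule, $W$ for which $\sigma(W)$ is as large as possible.

\begin{theorem}\label{king}
Given $X$ and $\sigma\in\Z^{Q_0}$, one can efficiently compute subrepresentations $W^-\subseteq W^+$ and an algebra $B\subseteq\End(W^+/W^-)$ containing the maps induced by all $e_v$ and $X_a$, such that the maximizers are exactly the preimages of the $B$-submodules of $W^+/W^-$.
\end{theorem}

Let $A\subseteq\End(V)$ be an algebra that contains the $e_v$. On $A$-modules the function $\sigma(W)=\sum_v\sigma(v)\dim e_vW$ is additive in short exact sequences. The \emph{type} of a simple $A$-module $S$ is the vector $\beta=(\dim e_vS/\dim S)_v$. Its \emph{slope} is $\sigma(\beta):=\sigma(S)/\dim S$. Let $M(A)$ be the largest absolute value of a slope. The proof consists of three steps.
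\begin{enumerate}
\item We rewrite $\sigma$ as a weight whose entries are the slopes.
\item We maximize up to an error of $M(A)/\mathrm{poly}(d)$.
\item We use this to halve $M(A)$ without losing a maximizer.
\end{enumerate}

\subsection*{Step 1}

\begin{lemma}\label{types}
One can efficiently compute the radical $J$ of $A$, the types $\beta$ of the simple $A$-modules, and orthogonal idempotents $f_\beta\in A$ with sum $1$, such that
\[ \sigma(W)=\sum_\beta\sigma(\beta)\dim f_\beta W\quad\text{for every $A$-module }W. \]
\end{lemma}
\begin{proof}
In characteristic zero $J=\{x\in A\mid\tr(xA)=0\}$. Let $A_0\subseteq A$ be the preimage of the center of $A/J$. For each $v$, solve the linear equations $\tr((x_v-e_v)A_0)=0$ for $x_v\in A_0$. Every simple module $S$ occurs in $V$. Testing against lifts of the central idempotents of $A/J$, we see that the equations say precisely that $x_v$ acts on each $S$ by the scalar $\dim e_vS/\dim S$.

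On $\bigoplus_kJ^kV/J^{k+1}V$ the $x_v$ are thus simultaneously diagonalizable. Their eigenvalues are fractions in $[0,1]$ with denominator at most $d$. Trying all of these, one vertex at a time, gives the joint eigenspaces and hence the types.

Choose an integer combination $x$ of the $x_v$ that has different eigenvalues for different types. Let $f_\beta$ be the projection onto the corresponding generalized eigenspace of $x$. It is a polynomial in $x$. It acts as the identity on simple modules of type $\beta$ and as zero on the others. The formula therefore holds for simple $W$, and both sides are additive.
\end{proof}

\subsection*{Step 2}

The reduction to (A1) in the next proof is the one of \cite{DM18,Hus}.

\begin{lemma}\label{approx}
Let $U$ be an $A$-module, and let $\eta$ and $\rho>0$ be rational. A submodule of $U$ that maximizes $\sigma+\eta\dim$ up to an additive error $\rho$ can be computed with a number of operations polynomial in the size of the input and in $(M(A)+|\eta|)/\rho$.
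\end{lemma}
\begin{proof}
Round each $\sigma(\beta)+\eta$ to the nearest multiple $w_\beta\rho/\dim U$ of $\rho/\dim U$. This changes the value of every submodule by at most $\rho/2$. So it suffices to maximize $w(W):=\sum_\beta w_\beta\dim f_\beta W$ exactly. Let $\mathcal B$ be the space of block matrices
\[ \bigoplus_{w_\beta>0}(f_\beta U)^{w_\beta}\longrightarrow\bigoplus_{w_{\beta'}<0}(f_{\beta'}U)^{-w_{\beta'}} \]
with blocks in $f_{\beta'}Af_\beta$. For a subspace $Z$ of the domain, let $W$ be the submodule generated by the components of the vectors in $Z$. Then $Z\subseteq\bigoplus(f_\beta W)^{w_\beta}$ and $\mathcal BZ=\bigoplus(f_{\beta'}W)^{-w_{\beta'}}$. Hence $\dim Z-\dim\mathcal BZ\le w(W)$. Conversely, for any submodule $W$ the subspace $Z=\bigoplus(f_\beta W)^{w_\beta}$ satisfies $\dim Z-\dim\mathcal BZ\ge w(W)$. So the subspace found by (A1) generates a maximizer of $w$.
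\end{proof}

The following is a robust form of the usual monotonicity in parametric submodular optimization.

\begin{lemma}\label{sandwich}
Let $\sigma^*$ be the maximum of $\sigma$ on the submodules of $U$, and let $\eta>0$. Suppose that $U^\pm$ maximizes $\sigma\pm\eta\dim$ up to an error $\rho$. Then $\sigma(U^\pm)\ge\sigma^*-\eta\dim U-\rho$. If $W$ is a submodule with $\sigma(W)\ge\sigma^*-\rho'$ and $\rho+\rho'<\eta$, then $U^-\subseteq W\subseteq U^+$.
\end{lemma}
\begin{proof}
The first claim follows by comparing $U^\pm$ with a maximizer. For the second, note that
\[ \sigma(U^-\cap W)=\sigma(U^-)+\sigma(W)-\sigma(U^-+W)\ge\sigma(U^-)-\rho'. \]
If $U^-\not\subseteq W$, then passing from $U^-$ to $U^-\cap W$ increases $\sigma-\eta\dim$ by at least $\eta-\rho'>\rho$, which is impossible. The same argument applies to $U^+$ and $U^++W$.
\end{proof}

\subsection*{Step 3}

The idea is to view $\End(V)$ as a direct sum of copies of $V$. The stabilizer of a maximizer is then a nearly maximal submodule of $\End(V)$, and Lemma~\ref{sandwich} finds a submodule contained in all these stabilizers at once.

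\begin{lemma}\label{halve}
Suppose that $M(A)>0$. One can efficiently compute submodules $V^-\subseteq V^+$ of $V$ and an algebra $A'\subseteq\End(V^+/V^-)$ containing the image of $A$, with the following properties. Every maximizer $W$ lies between $V^-$ and $V^+$, the space $W/V^-$ is an $A'$-submodule, and all slopes of $A'$ have absolute value at most $M(A)/2$.
\end{lemma}
\begin{proof}
Put $\eta:=M(A)/(28d^5)$ and $\delta:=2d\eta$. Compute $V^\pm$ maximizing $\sigma\pm\eta\dim$ up to the error $\eta/2$. By Lemma~\ref{sandwich}, all maximizers lie between $V^-$ and $V^+$, and $\sigma(V^\pm)$ is within $\delta$ of the maximum. Let $\bar V:=V^+/V^-$ and $k:=\dim\bar V$, where we may assume $k>0$. Let $\bar A$ be the image of $A$ in $\End(\bar V)$, and let $\bar\sigma$ be the maximum of $\sigma$ on the submodules of $\bar V$. Then
\[ 0\le\bar\sigma\le\delta,\qquad\sigma(\bar V)\ge\bar\sigma-\delta. \]
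A submodule of $\bar V^l$ has a filtration whose $l$ factors embed in $\bar V$, so its weight is at most $l\bar\sigma$.

Under left multiplication we have $\End(\bar V)\cong\bar V^k$. For a maximizer $W\subseteq\bar V$ of dimension $w$ consider
\[ L_W:=\{x\in\End(\bar V)\mid xW\subseteq W\}\cong W^w\oplus\bar V^{k-w}. \]
This is a submodule containing $\bar A$, and $\sigma(L_W)\ge k\bar\sigma-d\delta$. So $L_W$ is within $d\delta$ of the maximal weight of a submodule containing $\bar A$, and that maximum is at least $-d\delta$.

Apply Lemma~\ref{approx} to $\End(\bar V)/\bar A$ to find a submodule $L\supseteq\bar A$ that maximizes $\sigma-3d\delta\cdot\dim$ among these submodules up to the error $d\delta$. Lemma~\ref{sandwich} gives $L\subseteq L_W$ for every maximizer $W$, and
\[ \sigma(L)\ge-d\delta-3d^3\delta-d\delta\ge-5d^3\delta. \]
Let $A'$ be the algebra generated by $L$. Every maximizer is an $A'$-submodule.

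Now let $W$ be any $A'$-submodule of $\bar V$, with basis $b_1,\dots,b_w$. The map $L^w\to W$, $(x_i)\mapsto\sum_ix_ib_i$ is $A$-linear, and it is surjective because $1\in L$. Its kernel embeds in $\bar V^{kw}$ and so has weight at most $d^2\delta$. It follows that
\[ -6d^4\delta\le w\,\sigma(L)-d^2\delta\le\sigma(W)\le\delta. \]
Every composition factor $S$ of the $A'$-module $\bar V$ therefore satisfies $|\sigma(S)|\le7d^4\delta=M(A)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{king}]
Start with the algebra generated by the $e_v$ and the $X_a$, whose slopes are bounded by $\|\sigma\|_\infty$, and apply Lemma~\ref{halve} repeatedly. A nonzero slope has absolute value at least $1/d$. So after $O(\log(2+d\|\sigma\|_\infty))$ rounds we reach a subquotient $W^+/W^-$ and an algebra $B$ all of whose slopes vanish. The preimages of the $B$-submodules are subrepresentations that all have the same weight, and they include all maximizers. Hence they are exactly the maximizers.
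\end{proof}

In particular we can test $\sigma$-semistability. If $X$ is $\sigma$-semistable, then $W^-=0$, $W^+=V$, and the $B$-submodules are the tight subrepresentations. In this case the composition factors of the $B$-module $V$ are $\sigma$-stable, and $X$ is $\sigma$-polystable if and only if the radical of $B$ is zero.

\section{Optimal degenerations}\label{sec:degen}

From now on $Q$ is bipartite. The goal of this section is the following theorem.

\begin{theorem}\label{degen}
Let $X$ be $\sigma$-semistable and $c\in\Z^{Q_1}$. One can efficiently compute $\nu$, together with an eigenbasis and the eigenvalues, such that $\lambda=(\nu,dc)$ is admissible for $X$ and its limit $X^0$ has the following properties.
\begin{enumerate}
\item $X^0$ is $\sigma$-polystable.
\item $P_\sigma(X^0)$ is the face of $P_\sigma(X)$ on which $p\mapsto c\cdot p$ is minimal.
\end{enumerate}
\end{theorem}

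\subsection{Cost scaling}

We call $\nu$ \emph{optimal for $c$} if it maximizes $\sigma(\nu)$ subject to $(\nu,c)$ being admissible. By Lemma~\ref{limit}, admissibility implies $\sigma(\nu)\le c\cdot p$ for all $p\in P_\sigma(X)$. Admissible $\nu$ exist because $Q$ is bipartite, so optimal $\nu$ exist too.

\begin{lemma}\label{optimal}
Let $(\nu,c)$ be admissible with limit $X^0$. Then $\nu$ is optimal for $c$ if and only if $X^0$ is $\sigma$-semistable. In this case $P_\sigma(X^0)$ is the face of $P_\sigma(X)$ on which $c\cdot p$ is minimal.
\end{lemma}
\begin{proof}
By Lemma~\ref{limit}, $P_\sigma(X^0)=\{p\in P_\sigma(X)\mid c\cdot p=\sigma(\nu)\}$. If $X^0$ is $\sigma$-semistable, this set is nonempty. So $\nu$ is optimal and the set is the stated face.

Otherwise let $W$ be the smallest maximizer of $X^0$. It has $\sigma(W)>0$. The element $z^\nu$ maps $X^0$ to a twist of $X^0$, so it permutes the maximizers and preserves $W$. Choose an eigenbasis of $\nu$ that contains a basis of $W$, and increase by one the eigenvalues on this basis of $W$. In \eqref{admissible}, the strict inequalities remain valid. The equalities belong to entries of $X^0$, and they remain valid because $W$ is a subrepresentation of $X^0$. The value $\sigma(\nu)$ has increased by $\sigma(W)$, so $\nu$ was not optimal.
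\end{proof}

\begin{lemma}\label{scaling}
Given an optimal $\nu$ for $c$ and a vector $c'\in2c+\{0,1\}^{Q_1}$, one can efficiently compute an optimal $\nu'$ for $c'$ with $0\le\nu'_i-2\nu_i\le d$ in a basis adapted to both filtrations.
\end{lemma}
\begin{proof}
By Lemma~\ref{optimal}, $2\nu$ is optimal for $2c$. Also $(2\nu,c')$ is admissible.

We first show that such a $\nu'$ exists. Take any optimal filtration for $c'$, and bases of the $V_v$ adapted to both this filtration and that of $2\nu$. We regard both as diagonal in these bases. Since $\sigma(V)=0$, adding a constant to all eigenvalues preserves optimality. So among the diagonal optimal $\nu'$ with $\delta_i:=\nu'_i-2\nu_i\ge0$ for all $i$, we can pick one with $\sum_i\delta_i$ minimal. Then $\min_i\delta_i=0$.

Suppose that some integer $k\ge1$ is not among the $\delta_i$, while $I:=\{i\mid\delta_i>k\}$ is nonempty. Let $1_I$ be the diagonal projection onto these basis vectors. For every nonzero entry $(X_a)_{ij}$ we have
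\begin{align*}
2c(a)+2\nu_i-2\nu_j&\ge-1+\delta_j-\delta_i\ge1&&\text{if }j\in I,\ i\notin I,\\
c'(a)+\nu'_i-\nu'_j&\ge\delta_i-\delta_j\ge2&&\text{if }i\in I,\ j\notin I.
\end{align*}
By the first line $(2\nu+1_I,2c)$ is admissible, so $\sigma(1_I)\le0$. By the second line $(\nu'-1_I,c')$ is admissible, so $\nu'-1_I$ is optimal for $c'$. This contradicts the choice of $\nu'$. Hence the values $\delta_i$ have no gaps, and $\delta_i\le d$.

Let $F$ be the filtration of $2\nu$. It remains to optimize over the filtrations $F'$ that are admissible for $c'$ and satisfy $F^k\subseteq F'^k\subseteq F^{k-d}$. Form a quiver representation with the space $F_v^{k-d}/F_v^k$ at the vertex $(v,k)$. Its maps are $(v,k+1)\to(v,k)$, induced by inclusion, and $(ta,k)\to(ha,k-c'(a))$, induced by $X_a$. The total dimension is $d^2$, so only $d^2$ vertices can carry a nonzero space, and we discard the others. The subrepresentations correspond to the filtrations $F'$. If the vertex $(v,k)$ has weight $\sigma(v)$, then $F'$ has weight $\sigma(\nu')-\sigma(2\nu)$. So Theorem~\ref{king} finds an optimal $F'$.
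\end{proof}

\begin{proof}[Proof of Theorem~\ref{degen}]
Adding the same integer to all $c(a)$ and to the eigenvalues of $\nu$ at all sources does not change \eqref{admissible}, and it changes $\sigma(\nu)$ by a constant. So in the search for an optimal $\nu$ we may assume $c\ge0$. For $c=0$ the choice $\nu=0$ is optimal by Lemma~\ref{optimal}. Reading the binary digits of $c$ from the top and applying Lemma~\ref{scaling} to each, we obtain an optimal $\nu$ for $c$. Its eigenvalues have polynomial bit length. Its limit $X'$ satisfies (2).

Let $B$ be the algebra of Theorem~\ref{king} for $X'$, and let $J$ be its radical. The space $J^{k+1}V$ is the intersection of the maximal proper tight subrepresentations of $J^kV$. Since $z^\nu$ permutes the tight subrepresentations of $X'$, it preserves each $J^kV$. We can therefore compute $\mu\in\g$ that commutes with $\nu$, has eigenvalues in $\{0,\dots,d-1\}$, and has the filtration $(J^kV)_k$. The limit $X^0$ of $X'$ under $(\mu,0)$ is isomorphic to $\bigoplus_kJ^kV/J^{k+1}V$, which is $\sigma$-polystable. Since $\sigma(\mu)=\sum_{k\ge1}\sigma(J^kV)=0$, we have $P_\sigma(X^0)=P_\sigma(X')$. Finally, $|\mu_i-\mu_j|<d$ shows that $(d\nu+\mu,dc)$ is admissible for $X$ and has the limit $X^0$.
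\end{proof}

\subsection{Vertices and torus fixed points}

We call $X^0$ a \emph{$\sigma$-vertex} if it is $\sigma$-polystable and $P_\sigma(X^0)$ is a single point. Such a representation carries a grading, compare \cite{Wei}.

\begin{lemma}\label{vertex}
Let $X^0$ be a $\sigma$-vertex with $P_\sigma(X^0)=\{p\}$, and let $E:=\End(X^0)$.
\begin{enumerate}
\item There are unique $D_a\in\g$, for $a\in Q_1$, with $[D_a,X^0_b]=\delta_{ab}X^0_b$ for all $b$ and $\tr(D_aE)=0$. They commute with each other and with $E$. They are diagonalizable with rational eigenvalues, and their joint eigenspaces can be computed efficiently.
\item The commutant $B_0$ of $E$ in $\End(V)$ is graded by $\Z^{Q_1}$ through the operators $[D_a,\cdot\,]$.
\item For $s=\exp(\xi)\in T$ put $\rho_\xi:=\exp(\sum_a\xi_aD_a)$. The stabilizer of $X^0$ in $\tG$ consists of the elements $(y\rho_\xi^{-1},s)$ with $y\in E^\times$.
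\item We have $p(a)=-\sigma(D_a)\in\Z$, and $\chi_{(\sigma,p)}$ is trivial on the stabilizer of $X^0$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $f\in R_{(k\sigma,p')}$ does not vanish at $X^0$, then $p'=kp$. For $k=0$ this uses \eqref{bounded}. So (K4) with $\kappa=\exp(\xi\cdot p)$ gives $s\cdot X^0\cong X^0$ for all $s\in T$. Thus $T$ permutes the finitely many isomorphism classes of stable summands $S$ of $X^0$. As $T$ is divisible, it fixes each of them.

The stabilizer of such an $S$ is then an extension of $T$ by $\Aut(S)=\C^\times$. It is a torus, so the extension splits. This gives a $\Z^{Q_1}$-grading of $S$ in which the arrow $a$ has as its degree the $a$-th unit vector. Since $S$ is indecomposable, any two occurring degrees differ by less than $d$ in each coordinate.

Let $D_a$ act on $S\otimes\C^{m_S}$ through the first factor, as the $a$-th coordinate of the degree minus its average over $S$. These operators have the properties in (1). Two solutions of the linear equations in (1) differ by an element of $E$ orthogonal to $E$ under the trace form, which is zero. The eigenvalues are fractions of absolute value and denominator at most $d$, so they can be found by trial. Statement (2) follows from $B_0=\prod_S\End_\C(S)$.

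We have $\rho_\xi\cdot X^0=s\cdot X^0$, and this gives (3). Since $\sigma(S)=0$ for all $S$, the character $\chi_{(\sigma,p')}$ takes the value $\exp(\sum_a\xi_a(\sigma(D_a)+p'(a)))$ on $(y\rho_\xi^{-1},s)$. A positive multiple of $(\sigma,p)$ is the weight of a semi-invariant that does not vanish at $X^0$, so its character is trivial on the stabilizer. Hence $p(a)=-\sigma(D_a)$. This is an integer, because subtracting the averages does not affect $\sigma(D_a)$.
\end{proof}

\begin{corollary}\label{optimize}
Let $X$ be $\sigma$-semistable. The vertices of $P_\sigma(X)$ are integral, and linear functions can be minimized over $P_\sigma(X)$ efficiently. Moreover, with $l:=d\|\sigma\|_\infty+1$ and $c_\sigma:=(1,l,\dots,l^{m-1})$, the limit that Theorem~\ref{degen} computes for $c=c_\sigma$ is a $\sigma$-vertex.
\end{corollary}
\begin{proof}
Every vertex is the unique minimizer of some integral $c$, so it is integral by Theorem~\ref{degen} and Lemma~\ref{vertex}. By \eqref{bounded}, the values of $c_\sigma$ on two distinct vertices are different, and they differ by less than $l^m$. So for integral $c$ the function $l^mc+c_\sigma$ has a unique minimizer, and this point also minimizes $c$. We apply Theorem~\ref{degen} to $l^mc+c_\sigma$ and read off the minimizer from Lemma~\ref{vertex}(4).
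\end{proof}

\section{Computing the closed orbit}\label{sec:closed}

\begin{theorem}\label{closed}
Given $X$ and $\Lambda$, one can efficiently compute $\sigma\in\Z^{Q_0}$ and a $\sigma$-polystable representation $X^0$ that lies in the closed orbit in $\overline{G_\Lambda\cdot X}$.
\end{theorem}

We will pass to the smallest face of $C(X)$ that contains $C(X)\cap\Lambda_\R$, where $\Lambda_\R$ is the real span of $\Lambda$. To find this face we need a separation oracle.

\begin{lemma}\label{separation}
The cone $C(X)$ is defined by inequalities of polynomial bit length, and its separation problem can be solved efficiently.
\end{lemma}
\begin{proof}
For a fixed basis, the conditions \eqref{admissible} define a cone of vectors $(\nu,c)\in\R^{d+m}$ by inequalities with coefficients $0,\pm1$. This cone is generated by integer vectors of polynomial bit length. So the first claim follows from \eqref{HM}.

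Let a rational point $(\sigma,p)$ be given, and scale it to be integral. If $X$ is not $\sigma$-semistable, then either $\sigma(V)\neq0$, or Theorem~\ref{king} finds a subrepresentation $W$ with $\sigma(W)>0$. By (K1), either case gives a constraint that is valid for $C(X)$ and violated by $(\sigma,p)$.

Otherwise, by Corollary~\ref{optimize} and (A3), we either confirm $p\in P_\sigma(X)$ or find an integral $c$ with $c\cdot p<c\cdot p'$ for all $p'\in P_\sigma(X)$. In the second case let $\lambda$ be given by Theorem~\ref{degen}, and let $p'$ minimize $c$. Then $\langle(\sigma,p'),\lambda\rangle=0$, so $\langle(\sigma,p),\lambda\rangle<0$. On the other hand $\langle\cdot,\lambda\rangle\ge0$ on $C(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed}]
By Lemma~\ref{separation} and (A3) we find an integral point $\gamma=(\sigma,p)$ in the relative interior of $C(X)\cap\Lambda_\R$. Corollary~\ref{optimize} solves the separation problem for the normal cone
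\[ \{c\mid c\cdot p\le c\cdot p'\text{ for all }p'\in P_\sigma(X)\}. \]
So we also find an integral $c$ in the relative interior of this cone. The face of $P_\sigma(X)$ on which $c$ is minimal then contains $p$ in its relative interior. Let $\lambda$ and $X^0$ be given by Theorem~\ref{degen}.

\emph{The points $X$ and $X^0$ have the same $G_\Lambda$-invariants.} Since $\gamma\in C(X^0)$, we have $\langle\gamma,\lambda\rangle=0$. The function $\langle\cdot,\lambda\rangle$ is nonnegative on $C(X)\cap\Lambda_\R$ and vanishes at a relative interior point, so it vanishes on this cone. By Lemma~\ref{limit}, $f(X^0)=f(X)$ for every $f$ with weight in $\Lambda$.

\emph{The point $\gamma$ lies in the relative interior of $C(X^0)$.} By (K1), the projection of $C(X^0)$ to $\R^{Q_0}$ is the cone of weights for which $X^0$ is semistable. It lies in the space of weights that vanish on all stable summands $S$ of $X^0$. It contains a neighbourhood of $\sigma$ in this space, because $\sigma$ is negative on the finitely many dimension vectors of proper nonzero subrepresentations of each $S$. So $\sigma$ is in the relative interior of the projection, and $p$ is in the relative interior of the fibre $P_\sigma(X^0)$. The claim follows from \cite[Theorem 6.8]{Roc}.

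\emph{The orbit $G_\Lambda\cdot X^0$ is closed.} It suffices to show this for the identity component $G^\circ$ of $G_\Lambda$. There is a one parameter subgroup $\lambda'$ of $G^\circ$ under which $X^0$ has a limit $X'$ with closed $G^\circ$-orbit \cite[Theorem 1.4]{Kempf}. As $\gamma\in\Lambda_\R$, we have $\langle\gamma,\lambda'\rangle=0$. By the previous paragraph, $\langle\cdot,\lambda'\rangle$ then vanishes on all of $C(X^0)$. So $X^0$ and $X'$ have the same $\SL_\alpha$-invariants by Lemma~\ref{limit}. The orbit $\SL_\alpha\cdot X^0$ is closed by (K3). Hence $X^0\in\overline{\SL_\alpha\cdot X'}\subseteq G^\circ\cdot X'$.

A closed orbit with the same invariants as $X$ is the closed orbit in $\overline{G_\Lambda\cdot X}$.
\end{proof}

\section{Orbit equality for polystable representations}\label{sec:equality}

For two representations $X,Y$ let
\[ \mathcal T(X,Y):=\{h\in\tG\mid h\cdot X\in\SL_\alpha\cdot Y\}. \]
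Since $G_\Lambda$ contains $\SL_\alpha$, the points $X$ and $Y$ lie in the same $G_\Lambda$-orbit if and only if $\mathcal T(X,Y)$ meets $G_\Lambda$.

\begin{theorem}\label{equality}
Let $X$ be $\sigma$-polystable and let $Y$ be arbitrary. One can efficiently either conclude that $\mathcal T(X,Y)$ is empty, or compute $\gamma_1,\dots,\gamma_r\in\Gamma$ and $\kappa_1,\dots,\kappa_r\in\Q(i)^\times$ such that
\[ \mathcal T(X,Y)=\{h\in\tG\mid\chi_{\gamma_j}(h)=\kappa_j\text{ for all }j\}. \]
\end{theorem}

In Section~\ref{sec:normal} we construct the normal form. In Section~\ref{sec:twists} we use it to determine the possible twists. In Section~\ref{sec:proof} we add the equations for the determinants.

\subsection{A normal form near a vertex}\label{sec:normal}

Fix a $\sigma$-vertex $X^0$ and $c\in\Z^{Q_1}$, and keep the notation of Lemma~\ref{vertex}. Consider the linear map
\[ \partial:\g\to\Rep_\alpha(Q),\qquad(\partial Z)_a:=ZX^0_a-X^0_aZ, \]
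whose kernel is $E$. On both spaces we have left and right multiplication by $E$. We also have operators $\Delta_a$, given by
\[ \Delta_aZ:=[D_a,Z]\quad\text{on }\g,\qquad(\Delta_aN)_b:=[D_a,N_b]-\delta_{ab}N_b\quad\text{on }\Rep_\alpha(Q). \]
The $\Delta_a$ are simultaneously diagonalizable and commute with the multiplications. So all these operators together generate a semisimple algebra $\mathcal H$, and $\partial$ is $\mathcal H$-linear. Hence there is an $\mathcal H$-linear map $\pi:\Rep_\alpha(Q)\to\g$ with $\partial\pi\partial=\partial$. We compute one by solving a linear system. Then $\Pi:=\partial\pi$ is an $\mathcal H$-linear projection onto the image of $\partial$.

Suppose that $(\nu,c)$ fixes $X^0$. Then $[\nu,X^0_a]=-c(a)X^0_a$ for all $a$, and therefore
\begin{equation}\label{nu}
\nu+\sum_ac(a)D_a\in E.
\end{equation}
Given two such elements $\nu,\nu'$, define the \emph{$(\nu',\nu)$-degree} on $\g$ and on $\Rep_\alpha(Q)$ as the eigenvalue of
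\[ Z\mapsto\nu'Z-Z\nu\qquad\text{and}\qquad N\mapsto(\nu'N_a-N_a\nu+c(a)N_a)_a. \]
By \eqref{nu} this operator belongs to $\mathcal H$. So $\partial$, $\pi$ and $\Pi$ preserve degrees. A representation $X$ has the limit $X^0$ under $(\nu,c)$ exactly when all components of $X-X^0$ have positive $(\nu,\nu)$-degree.

We call $X$ \emph{normal} if it has the limit $X^0$ under $(\nu,c)$ for some $\nu$, and $\Pi(X-X^0)=0$.

\begin{lemma}\label{normalize}
Given $X$ and $\nu$ such that $X$ has the limit $X^0$ under $(\nu,c)$, one can efficiently compute $u\in\SL_\alpha$ such that $u\cdot X$ is normal.
\end{lemma}
\begin{proof}
We use the $(\nu,\nu)$-degree. Put $N:=X-X^0$, and suppose that $k>0$ is the lowest degree occurring in $\Pi N$. Let $Z$ be the component of degree $k$ of $\pi N$. It is nilpotent, so $1-Z\in\SL_\alpha$. We have
\[ (1-Z)\cdot X=X^0+N-\partial Z+(\text{terms of degree}>k). \]
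This representation still has the limit $X^0$. Since $\Pi\partial Z=\partial Z$ is the component of degree $k$ of $\Pi N$, all components of degree at most $k$ are now killed by $\Pi$. At most $md^2$ different degrees occur, so we finish after at most $md^2$ steps.
\end{proof}

\begin{lemma}\label{rigid}
If $X$ and $Y$ are normal and $h\cdot X=Y$ for some $h\in\tG$, then $h$ stabilizes $X^0$.
\end{lemma}
\begin{proof}
Let $\nu$ and $\nu'$ belong to $X$ and $Y$, and write $h=(g,s)$ with $s=\exp(\xi)$. The element $h_0:=(\rho_\xi^{-1},s)$ stabilizes $X^0$. It acts on $\Rep_\alpha(Q)$ as $\exp(-\sum_a\xi_a\Delta_a)$, so it commutes with $\Pi$. By \eqref{nu} it also commutes with $(\nu,c)$. Hence $h_0\cdot X$ is normal. Replacing $X$ by $h_0\cdot X$ and $h$ by $hh_0^{-1}$, we may assume $s=1$.

Write $X=X^0+N$ and $Y=X^0+N'$. The equation $gX=Yg$ becomes $\partial g=N'g-gN$. Applying $\Pi$ gives
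\[ \partial g=\Pi(N'g-gN). \]
Decompose $g=\sum_lg_l$ by $(\nu',\nu)$-degree, and suppose that $k$ is minimal with $\partial g_k\neq0$. For $l<k$ we have $g_l\in E$, so
\[ \Pi(N'g_l-g_lN)=(\Pi N')g_l-g_l(\Pi N)=0. \]
The components of $N'$ have positive $(\nu',\nu')$-degree and those of $N$ have positive $(\nu,\nu)$-degree. So for $l\ge k$, all components of $N'g_l-g_lN$ have $(\nu',\nu)$-degree greater than $k$. Thus $\partial g$ has no component of degree $k$, which is a contradiction. We conclude that $g\in E$.
\end{proof}

Next we bring two given representations into normal form near a common vertex.

\begin{lemma}\label{common}
Let $X$ be $\sigma$-semistable and let $Y$ be arbitrary. One can efficiently either conclude that $Y\notin\tG\cdot X$, or compute a $\sigma$-vertex $X^0$ with $P_\sigma(X^0)=\{p\}$ and elements $u\in\SL_\alpha$, $g_0\in\GL_\alpha$ such that $u\cdot X$ and $g_0^{-1}\cdot Y$ are normal. In the second case
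\begin{equation}\label{deteq}
\chi_{(\sigma,p)}(h)=\chi_{(\sigma,p)}(g_0,1)\quad\text{for all }h\in\mathcal T(X,Y).
\end{equation}
\end{lemma}
\begin{proof}
If $Y$ is not $\sigma$-semistable, then $Y\notin\tG\cdot X$. Otherwise apply Theorem~\ref{degen} with $c_\sigma$ to both $X$ and $Y$. By Corollary~\ref{optimize} the limits $X^0$ and $Y^0$ are $\sigma$-vertices.

Suppose that $Y=h\cdot X$. Then $P_\sigma(X)=P_\sigma(Y)$, so both limits belong to the same vertex $p$. Let $f\in R_{(k\sigma,p')}$. By Lemma~\ref{limit}, $f$ vanishes at $X^0$ and $Y^0$ unless $p'=kp$, and in that case $f(X^0)=f(X)$ and $f(Y^0)=f(Y)$. So (K4) with $\kappa=\chi_{(\sigma,p)}(h)$ gives $X^0\cong Y^0$.

We test this with (A2), and conclude $Y\notin\tG\cdot X$ if it fails. If $g\cdot X^0=Y^0$, then $X$ and $g^{-1}\cdot Y$ both have the limit $X^0$ under one parameter subgroups with the same torus part $c=dc_\sigma$. Lemma~\ref{normalize} provides $u$ and $g_0$.

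Finally, if $h\cdot X=Y$, then $g_0^{-1}hu^{-1}$ stabilizes $X^0$ by Lemma~\ref{rigid}. Now \eqref{deteq} follows from Lemma~\ref{vertex}(4), because characters are trivial on $\SL_\alpha$.
\end{proof}

\subsection{The set of twists}\label{sec:twists}

For tuples of square matrices that generate semisimple algebras, conjugacy is detected by traces of words, and each of these traces is homogeneous under twisting. A bipartite quiver has no cycles, so at first there are no traces to use. The normal form supplies the missing maps.

\begin{lemma}\label{twists}
Let $X$ and $Y$ be $\sigma$-polystable. One can efficiently either conclude that the set $\{s\in T\mid s\cdot X\cong Y\}$ is empty, or describe it by polynomially many equations $s^q=\kappa$ with $q\in\Z^{Q_1}$ and $\kappa\in\Q(i)^\times$.
\end{lemma}
\begin{proof}
The set depends only on the isomorphism classes of $X$ and $Y$. So by Lemma~\ref{common} we may assume that both are normal near a $\sigma$-vertex $X^0$. Choose a homogeneous basis $x_1,\dots,x_l$ of the algebra $B_0$ of Lemma~\ref{vertex}(2), with degrees $q_1,\dots,q_l$. Consider the following tuples of endomorphisms of $V$:
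\[ X^+:=((X_a)_a,x_1,\dots,x_l),\qquad Y^+:=((Y_a)_a,x_1,\dots,x_l). \]
We give the entry indexed by $a$ the $a$-th unit vector as its degree. An element $s\in T$ acts on these tuples by multiplying each entry of degree $q$ by $s^q$.

\emph{We have $s\cdot X\cong Y$ if and only if $s\cdot X^+$ and $Y^+$ are conjugate under $\GL(V)$.} If $(g,s)\cdot X=Y$, then $g=y\rho_\xi^{-1}$ with $y\in E^\times$, by Lemma~\ref{rigid} and Lemma~\ref{vertex}(3). So $g\,(s^{q_i}x_i)\,g^{-1}=x_i$ for all $i$. Conversely, an element of $\GL(V)$ that conjugates $s\cdot X^+$ to $Y^+$ commutes with the degree zero part of $B_0$. This part contains the $e_v$, so the element lies in $\GL_\alpha$.

\emph{The space $V$ is a semisimple module for $X^+$ and for $Y^+$.} Let $W$ be invariant under $X^+$. As a $B_0$-module, $W$ is a direct sum of stable summands of $X^0$, so $\sigma(W)=0$. Thus $W$ is a tight subrepresentation of $X$, and by (K2) it is the image of an idempotent in $\End(X)$. The algebra $\End(X)$ is spanned by its units, and these lie in $E$ by Lemma~\ref{rigid}. So the idempotent commutes with $B_0$, and its kernel is an $X^+$-invariant complement of $W$. The same argument applies to $Y^+$.

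It follows that $s\cdot X\cong Y$ if and only if all words have the same trace on $s\cdot X^+$ and on $Y^+$. To make this a finite condition, we select a basis of words as in \cite{DM20}. Starting from the empty word, we greedily find words $w_1,\dots,w_k$, with $k\le d^2$, whose values at $X^+$ form a basis of the algebra generated by $X^+$. If their values at $Y^+$ do not form a basis of the algebra generated by $Y^+$, the set is empty. Otherwise, for every letter $\ell$ we compute the structure constants in
\[ (\ell w_i)(X^+)=\sum_j\theta_{\ell ij}\,w_j(X^+),\qquad(\ell w_i)(Y^+)=\sum_j\theta'_{\ell ij}\,w_j(Y^+). \]
Consider the conditions
\[ \theta'_{\ell ij}=s^{\deg\ell+\deg w_i-\deg w_j}\,\theta_{\ell ij},\qquad\tr w_i(Y^+)=s^{\deg w_i}\tr w_i(X^+). \]
They say that $s\cdot X^+$ and $Y^+$ have the same structure constants and the same traces on the basis words. So they are necessary for conjugacy, and they imply that all words have equal traces. Each condition is either vacuous, or impossible, or of the required form.
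\end{proof}

\subsection{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{equality}]
We test whether $Y$ is $\sigma$-polystable using Theorem~\ref{king}. If it is not, then $\mathcal T(X,Y)$ is empty. Otherwise let
\[ \Gamma_0:=\{\tau\in\Z^{Q_0}\mid\tau(S)=0\text{ for all stable summands $S$ of }X\}. \]
Lemma~\ref{types}, applied to the algebra of Theorem~\ref{king}, gives the dimension vectors of the $S$ up to scalars. So we can compute a basis $\tau_1,\dots,\tau_k$ of $\Gamma_0$. Put
\[ \sigma_0:=\sigma,\qquad\sigma_j:=d\|\tau_j\|_\infty\,\sigma+\tau_j\quad(1\le j\le k). \]
These weights generate $\Gamma_0$. A proper nonzero subrepresentation $W$ of a stable summand has $\sigma(W)\le-1$ and $\tau_j(W)\le d\|\tau_j\|_\infty$. Hence $X$ is $\sigma_j$-semistable for every $j$.

We apply Lemma~\ref{twists} with $\sigma$, and Lemma~\ref{common} with each $\sigma_j$. If one of these calls reports that there is no solution, then $\mathcal T(X,Y)$ is empty. Otherwise we output the equations $\chi_{(0,q)}(h)=\kappa$ from Lemma~\ref{twists}, together with the equation \eqref{deteq} for each $\sigma_j$. All of them hold on $\mathcal T(X,Y)$.

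Conversely, let $h=(g,s)$ satisfy these equations. By Lemma~\ref{twists} there is $g'\in\GL_\alpha$ with $(g',s)\cdot X=Y$. The element $(g',s)$ satisfies the equations too. Comparing the two instances of \eqref{deteq}, we see that the vector $(\det g_v/\det g'_v)_v\in(\C^\times)^{Q_0}$ is annihilated by every $\sigma_j$, and hence by $\Gamma_0$.

The determinant map sends an element $(y_S)_S$ of $\Aut(X)=\prod_S\GL_{m_S}$ to $(\prod_S\det(y_S)^{\dim S_v})_v$. Its image is a subtorus of $(\C^\times)^{Q_0}$ with annihilator $\Gamma_0$, so it contains the vector above. Thus there is $y\in\Aut(X)$ such that $g'y$ and $g$ have the same determinants. We have $(g'y,s)\cdot X=Y$, and therefore $h\in\mathcal T(X,Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{bipartite} we may assume that $Q$ is bipartite. Theorem~\ref{closed} solves the third task, and the first task is a special case of the second. For the second task, use Theorem~\ref{closed} to replace $X$ and $Y$ by points of the closed orbits in their orbit closures. The original closures meet if and only if the new points lie in the same $G_\Lambda$-orbit.

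Now $X$ is $\sigma$-polystable for a known $\sigma$, so Theorem~\ref{equality} applies. If it finds that $\mathcal T(X,Y)$ is empty, the closures are disjoint. Otherwise we add to its output the equations $\chi_\gamma(h)=1$ for the generators $\gamma$ of $\Lambda$. It remains to decide whether the resulting system $\chi_{\gamma_j}(h)=\kappa_j$ has a solution $h\in\tG$.

Every homomorphism $\Gamma\to\C^\times$ has the form $\gamma\mapsto\chi_\gamma(h)$, and $\C^\times$ is divisible. So a solution exists if and only if $\prod_j\kappa_j^{k_j}=1$ for every integer relation $\sum_jk_j\gamma_j=0$. We compute a basis of the lattice of relations and check each of its elements by repeated squaring.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{BPP}]
Run the algorithm of Theorem~\ref{main}, and store each element of $\Q(i)$ as $(x+iy)/z$, where the integers $x,y,z$ are given by division free arithmetic circuits. Each arithmetic operation adds a bounded number of gates, so the circuits have polynomial size. Whether such a circuit evaluates to zero can be decided in randomized polynomial time, with exponentially small error probability, by evaluating it modulo random integers \cite{Sch,ABKM}. The algorithm makes polynomially many zero tests, and all its other steps are deterministic.
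\end{proof}

\begin{thebibliography}{BFGOWW19}

\bibitem[ABKM09]{ABKM} E.~Allender, P.~B\"urgisser, J.~Kjeldgaard-Pedersen and P.~B.~Miltersen. On the complexity of numerical analysis. \emph{SIAM J. Comput.} 38, 2009.

\bibitem[AGLOW18]{AGLOW} Z.~Allen-Zhu, A.~Garg, Y.~Li, R.~Oliveira and A.~Wigderson. Operator scaling via geodesically convex optimization, invariant theory and polynomial identity testing. \emph{STOC} 2018.

\bibitem[BDMWW21]{BDMWW} P.~B\"urgisser, M.~L.~Do\u{g}an, V.~Makam, M.~Walter and A.~Wigderson. Polynomial time algorithms in invariant theory for torus actions. \emph{CCC} 2021.

\bibitem[BFGOWW19]{BFGOWW} P.~B\"urgisser, C.~Franks, A.~Garg, R.~Oliveira, M.~Walter and A.~Wigderson. Towards a theory of non-commutative optimization: geodesic first and second order methods for moment maps and polytopes. \emph{FOCS} 2019.

\bibitem[BL08]{BL} P.~A.~Brooksbank and E.~M.~Luks. Testing isomorphism of modules. \emph{J. Algebra} 320, 2008.

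\bibitem[Che21]{Che} C.-Y.~Cheng. A deterministic algorithm for Harder--Narasimhan filtrations for representations of acyclic quivers. arXiv:2111.06428.

\bibitem[DKMV21]{DKMV} H.~Derksen, I.~Klep, V.~Makam and J.~Vol\v{c}i\v{c}. Ranks of linear matrix pencils separate simultaneous similarity orbits. arXiv:2109.09418.

\bibitem[DM18]{DM18} H.~Derksen and V.~Makam. Degree bounds for semi-invariant rings of quivers. \emph{J. Pure Appl. Algebra} 222, 2018.

\bibitem[DM20]{DM20} H.~Derksen and V.~Makam. Algorithms for orbit closure separation for invariants and semi-invariants of matrices. \emph{Algebra Number Theory} 14, 2020.

\bibitem[FR21]{FR} C.~Franks and P.~Reichenbach. Barriers for recent methods in geodesic optimization. \emph{CCC} 2021.

\bibitem[FS13]{FS} M.~A.~Forbes and A.~Shpilka. Explicit Noether normalization for simultaneous conjugation via polynomial identity testing. \emph{RANDOM} 2013.

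\bibitem[GLS88]{GLS} M.~Gr\"otschel, L.~Lov\'asz and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem[HI22]{HI} H.~Hirai and M.~Ikeda. A cost-scaling algorithm for computing the degree of determinants. \emph{Comput. Complexity} 31, 2022.

\bibitem[Hus21]{Hus} A.~Huszar. Non-commutative rank and stability of quiver representations. Preprint, 2021.

\bibitem[IOS24]{IOS} Y.~Iwamasa, T.~Oki and T.~Soma. Algorithmic aspects of semistability of quiver representations. arXiv:2407.06493.

\bibitem[IQ23]{IQ} G.~Ivanyos and Y.~Qiao. On the orbit closure intersection problems for matrix tuples under conjugation and left-right actions. \emph{SODA} 2023.

\bibitem[IQS18]{IQS} G.~Ivanyos, Y.~Qiao and K.~V.~Subrahmanyam. Constructive non-commutative rank computation is in deterministic polynomial time. \emph{Comput. Complexity} 27, 2018.

\bibitem[KB79]{KB} R.~Kannan and A.~Bachem. Polynomial algorithms for computing the Smith and Hermite normal forms of an integer matrix. \emph{SIAM J. Comput.} 8, 1979.

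\bibitem[Kem78]{Kempf} G.~R.~Kempf. Instability in invariant theory. \emph{Ann. of Math.} 108, 1978.

\bibitem[Kin94]{King} A.~D.~King. Moduli of representations of finite dimensional algebras. \emph{Quart. J. Math. Oxford} 45, 1994.

\bibitem[Lan75]{Lan} S.~G.~Langton. Valuative criteria for families of vector bundles on algebraic varieties. \emph{Ann. of Math.} 101, 1975.

\bibitem[Lun73]{Luna} D.~Luna. Slices \'etales. \emph{M\'em. Soc. Math. France} 33, 1973.

\bibitem[LW24]{LW} V.~Lysikov and M.~Walter. Complexity theory of orbit closure intersection for tensors: reductions, completeness, and graph isomorphism hardness. Preprint, 2024.

\bibitem[Maa26]{Maar} J.~Maar. On the gap of quiver representations. arXiv:2606.02805.

\bibitem[MFK94]{MFK} D.~Mumford, J.~Fogarty and F.~Kirwan. \emph{Geometric Invariant Theory}, third edition. Springer, 1994.

\bibitem[Roc70]{Roc} R.~T.~Rockafellar. \emph{Convex Analysis}. Princeton University Press, 1970.

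\bibitem[Sch79]{Sch} A.~Sch\"onhage. On the power of random access machines. \emph{ICALP} 1979.

\bibitem[Wei13]{Wei} T.~Weist. Localization in quiver moduli spaces. \emph{Represent. Theory} 17, 2013.

\end{thebibliography}

\end{document}
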